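\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Non-neutral, non-localized solutions for Euler-Poisson]{Non-neutral, non-localized global solutions for the electron Euler-Poisson system in $2D$ and $3D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

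\subjclass[2020]{35Q31 ; 35Q35}

\begin{abstract}
In dimensions two and three, we show that the constant equilibrium of the electron Euler-Poisson system is asymptotically stable under small smooth irrotational perturbations, with no condition of neutrality, localization or finite energy. At low frequencies, the data only need to be small in a scale-critical Besov space.
\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{Presentation of the equation}

We study a gas of electrons, of density $\rho$ and velocity $u$, moving in $\R^d$, $d\in\{2,3\}$, through a uniform background of ions at rest. With the pressure law $p(\rho)=\rho^2/2$ and in suitable units, its motion is governed by
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\partial_t\rho+\nabla\cdot(\rho u)=0\\
\partial_tu+u\cdot\nabla u=-\nabla\rho+E\\
E=\nabla\Delta^{-1}(\rho-1).
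\end{array}\right.
\end{equation}
We only consider irrotational flows. Near the equilibrium $(\rho,u)=(1,0)$, the system is then a quasilinear Klein-Gordon equation. We ask how little can be assumed on the perturbation at spatial infinity.

Germain, Masmoudi and Pausader \cite{GMP} showed that for $d=3$ a localized perturbation may carry a nonzero charge $\int(\rho_0-1)\,dx$, and they suggested that the same might be true for $d=2$. A charged perturbation in the plane has infinite electric energy, and so do slowly decaying perturbations in space. Three facts govern this regime.
\begin{enumerate}
\item A very long wave is almost a uniform oscillation, which shakes the shorter waves for a very long time. The transport that it produces is not perturbative. To leading order, however, it displaces the fluid by $-E$, so it can be removed by using $x+E$ as a coordinate.
\item What remains at low frequencies behaves like a cubic Schr\"odinger equation for $\rho-1$, with critical space $\dot H^{d/2-1}$. It includes a quadratic drift, which is too singular for Strichartz estimates at the critical level.
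\item For $d=2$, free waves with $L^2$ data are not in $L^2_tL^\infty_x$, the space in which quartic energy estimates are usually closed.
\end{enumerate}
We deal with the last two points by means of one bilinear estimate, which expresses that waves of different frequencies travel at different speeds.

\subsection{Main result}

With $P_\lambda$ the dyadic Littlewood-Paley projections, let $\cH^s=\dot B^{d/2-1}_{2,1}\cap\dot H^s$ be normed by
\begin{equation*}
\|f\|_{\cH^s}=\sum_{\lambda\le1}\lambda^{\frac d2-1}\|P_\lambda f\|_{L^2}+\Big(\sum_{\lambda>1}\lambda^{2s}\|P_\lambda f\|_{L^2}^2\Big)^{1/2}.
\end{equation*}
For $f\in\cH^s$, the series $\nabla\Delta^{-1}f=\sum_\lambda\nabla\Delta^{-1}P_\lambda f$ converges uniformly to a field vanishing at infinity. Velocities will always satisfy $u=\nabla\Delta^{-1}\dv u$, that is, they are curl-free and vanish at infinity.

\begin{thm}\label{Main}
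Let $d=3$ and $s\ge9$, or $d=2$ and $s\ge80$. There exists $\bar\eps>0$ such that, if $u_0$ is curl-free and vanishes at infinity, and
\begin{equation}\label{data}
\eps:=\|\rho_0-1\|_{\cH^s}+\|\dv u_0\|_{\cH^{s-1}}\le\bar\eps,
\end{equation}
then \eqref{EP} has a unique global solution with $(\rho-1,\dv u)\in C([0,\infty);\cH^s\times\cH^{s-1})$. Its norm in $\cH^s\times\cH^{s-1}$ remains $O(\eps)$, and
\begin{equation*}
\|(\rho(t)-1,u(t),E(t))\|_{L^\infty}\to0\quad\text{as }t\to+\infty.
\end{equation*}
Moreover it scatters: there exists $w_\infty\in\cH^{s-1}$ such that
\begin{equation*}
\big\|\jb{\nabla}(\rho(t)-1)-i\dv u(t)-e^{-it\jb{\nabla}}w_\infty\big\|_{\cH^{s-1}}\to0 .
\end{equation*}
\end{thm}

Bernstein's inequality gives at once the following special cases.

\begin{cor}\label{Cor}
For curl-free $u_0$, these conclusions hold in each of the following situations.
\begin{enumerate}
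\item $d=3$, $s=9$, and $\|(\rho_0-1,u_0)\|_{H^9}$ is small enough.
\item $d=2$, $s=80$, and $\|(\rho_0-1,u_0)\|_{H^{80}}+\|\rho_0-1\|_{L^p}$ is small enough, for some $p\in[1,2)$.
\end{enumerate}
\end{cor}

In dimension three, Guo \cite{Guo} treated neutral localized data, and \cite{GMP} treated $C_c^\infty$ perturbations which are small in $H^{10}\cap W^{5,1}$. Part (1) contains the existence and decay statements of \cite{GMP}. (We measure scattering in the norm of the data, which at low frequencies is weaker than the norm used there.) In dimension two, Ionescu and Pausader \cite{IP} and Li and Wu \cite{LW} treated neutral localized data. Part (2) removes neutrality, as suggested in \cite{GMP}.

The closest later work that we know of is by Hou and Yin \cite{HY}, on quasilinear Klein-Gordon equations with data of size $\eps$ in $H^{N+1}\times H^N$. They obtain global existence for $d=3$, $N\ge13$. For $d=2$ they obtain the lifespan $e^{c/\eps^2}$, and global existence when a weighted norm is also small. They point out that these results apply to \eqref{EP} with analogous data, which have finite energy. Theorem \ref{Main} needs neither finite energy nor a weight, and it is global in the plane. We also mention Schottdorf \cite{Sch} for semilinear equations without decay of the data, and Xu and Zhou \cite{XZ} for compactly supported data of low regularity in dimension three.

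Condition \eqref{data} allows $\rho_0-1$ to be a small multiple of $\jb{x}^{-\beta}$ for any $\beta>1$, so the charge may be infinite. Its low frequency part is the endpoint of the scale of $L^2$-based Besov spaces, in the sense that beyond it the density no longer controls the electric field. To see this, let $\psi$ be a real Schwartz function with spectrum in $\{1\le|\xi|\le2\}$ and $\nabla\Delta^{-1}\psi(0)\ne0$. The functions
\begin{equation*}
\frac{\log k}{k}\sum_{j=k+1}^{2k}2^{-j}\psi(2^{-j}x)
\end{equation*}
tend to $0$ in $\dot B^{d/2-1}_{2,q}$ for all $q>1$, and in $\dot H^\sigma$ for all $\sigma>d/2-1$, while their fields tend to infinity at every point. By contrast, we make no claim that the exponents $9$ and $80$ are optimal, and we do not treat flows with vorticity.

The proof uses Shatah's normal form \cite{Sha}, in a paradifferential form close to \cite{AD,HITW,IP}, together with the frequency envelopes of \cite{Tao}. The bilinear estimate comes from an interaction functional of the kind introduced in \cite{Bony,PV}. The idea of closing a quasilinear problem with non-localized data through such estimates is due to Ifrim and Tataru \cite{IT}; see also \cite{IPT}. In dimension one, $x+E$ is the Lagrangian coordinate of \cite{Daw}. The use of quadratic variation to obtain scattering follows \cite{KoT}.

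\section{Notations}

\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, where $C$ may depend on $s$, and $A\simeq B$ means $A\lesssim B\lesssim A$. We set $\jb{x}=\sqrt{1+|x|^2}$, $D=-i\nabla$, $\Lambda=\jb{D}$, $f^+=f$ and $f^-=\bar f$. The $L^2$ product is $\jb{f,g}$. Space-time norms are taken over $[0,T]\times\R^d$.

\item The letters $\lambda,\mu,\nu,\sigma,r,L$ denote dyadic numbers. We write $\ul\lambda=\min(\lambda,1)$, and $\mu\ll\lambda$ means $\mu\le2^{-20}\lambda$. The symbol of $P_{\le\lambda}$ is radial, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. We set $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$, $f_\lambda=P_\lambda f$ and $f_{\le\lambda}=P_{\le\lambda}f$.

\item A function is \emph{localized} at $\lambda$ if its spectrum lies in $\{2^{-6}\lambda\le|\xi|\le2^6\lambda\}$. The symbol of $\tilde P_\lambda$ is supported there, and equals $1$ for $2^{-5}\lambda\le|\xi|\le2^5\lambda$. We denote by $\Lambda_\lambda$ a smooth truncation of $\Lambda$ to frequencies $\simeq\lambda$, which agrees with $\Lambda$ on localized functions. Its kernel satisfies $\int|h|^l|\mathsf k_\lambda(h)|\,dh\lesssim\jb{\lambda}\lambda^{-l}$.

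\item We write $A\prec\Gamma f_1\cdots f_k$ if $|A(t,x)|\lesssim\Gamma\int\prod_j|f_j(t,x+h_j)|\,d\pi(h)$ for a probability measure $\pi$ independent of $t$. The notation $A\prec\Gamma\int f_1\cdots f_k$ means the same with the right-hand side integrated in $x$.

\item $T_m[f,g]$ is the pseudo-product with symbol $m(\xi_1,\xi_2)$, and $\xi_3=-\xi_1-\xi_2$. Given $(\lambda_1,\lambda_2,\lambda_3)$, let $\nu$ be the smallest of these numbers and $L$ the largest. Let $\eta$ be the frequency $\xi_j$ corresponding to $\nu$, and $\xi$ one of the other two. A \emph{symbol of size $\Gamma$} for this triple is supported where $\lambda_j/8\le|\xi_j|\le8\lambda_j$ for all $j$, and satisfies
\begin{equation*}
|\partial_\eta^\alpha\partial_\xi^\beta m|\lesssim\Gamma\nu^{-|\alpha|}L^{-|\beta|},\qquad|\alpha|+|\beta|\le10.
\end{equation*}

\item With $\phi_\sigma(x)=\sigma^d\jb{\sigma x}^{-d-1}$, we define
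\begin{equation*}
\cD(f,g)=\sup_h\|f(\cdot+h)g\|_{L^2_{t,x}},\qquad\cD_\sigma(f,g)=\cD\big((\phi_\sigma*|f|^2)^{1/2},g\big).
\end{equation*}
Both quantities are symmetric, and are seminorms in each argument. Clearly
\begin{equation}\label{Dtriv}
\cD_\sigma(f,g)\lesssim\cD(f,g),\qquad\cD_\sigma(f,g)\le\sigma^{d/2}\|f\|_{L^\infty L^2}\|g\|_{L^2L^2}.
\end{equation}
If $f$ is localized at $\mu$, then $|f|^2\lesssim\phi_\mu*|f|^2$, so that
\begin{equation}\label{Dloc}
\cD(f,g)\lesssim\jb{\mu}^{d/2}\cD_{\ul\mu}(f,g).
\end{equation}

\item Finally, $(q,p)=(4,4)$ if $d=2$, and $(q,p)=(2,6)$ if $d=3$.
\end{itemize}

\section{Preliminary steps}

Set
\begin{equation*}
n=\rho-1,\qquad c=2(\sqrt\rho-1),\qquad\theta=\dv u,\qquad w=\Lambda c-i\theta .
\end{equation*}
Then $n=c+c^2/4$, and \eqref{EP} becomes
\begin{equation*}
\partial_tc+\theta=-u\cdot\nabla c-\tfrac12c\theta,\qquad\partial_t\theta-\Lambda^2n=-u\cdot\nabla\theta-|\nabla u|^2 .
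\end{equation*}
In terms of $w$, this is an exactly quadratic equation:
\begin{equation}\label{eqw}
(\partial_t+i\Lambda)w=\cN:=-\Lambda\big(u\cdot\nabla c+\tfrac12c\theta\big)+i\big(u\cdot\nabla\theta+|\nabla u|^2-\tfrac14\Lambda^2(c^2)\big).
\end{equation}
Here $c=\Lambda^{-1}\operatorname{Re}w$ and $u=-\nabla\Delta^{-1}\operatorname{Im}w$, so that
\begin{equation}\label{uc}
u_\nu\prec\nu^{-1}w_\nu,\qquad c_\nu\prec\jb{\nu}^{-1}w_\nu,\qquad\nabla u_\nu,\ \nabla c_\nu\prec w_\nu .
\end{equation}
The principal part of $\cN$ is given by the skew-adjoint operator
\begin{equation*}
\cT[w]f=u\cdot\nabla f+\tfrac12\theta f+\tfrac i4\big(c\Lambda f+\Lambda(cf)\big),
\end{equation*}
which is $\R$-linear in $w$. We put
\begin{equation*}
\cT_r=\cT[w_{\le r}],\qquad\cL_r=\partial_t+i\Lambda+\cT_r,
\end{equation*}
and also $\cT^+=\cT$, $\cT^-f=\overline{\cT\bar f}$.

A \emph{quadratic expression of size $\Gamma$ at frequency $\lambda$} is a sum
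\begin{equation}\label{quad}
G=\sum_{\mu_1\le\mu_2}\ \sum_{\iota_1,\iota_2=\pm}T_m[w_{\mu_1}^{\iota_1},w_{\mu_2}^{\iota_2}],
\end{equation}
where each $m=m_{\mu_1\mu_2}^{\iota_1\iota_2}$ is a symbol of size $\Gamma$ for $(\mu_1,\mu_2,\lambda)$. Only the pairs with $\mu_2\simeq\lambda$, or with $\mu_1\simeq\mu_2\gtrsim\lambda$, occur in \eqref{quad}.

\begin{lem}\label{para}
Let $\chi$ be the symbol of $P_\lambda$, multiplied by a bump function adapted to a ball of radius $\delta\lambda$ with $\delta\le1$ (or by $1$, in which case $\delta=1$). If $r\le2^{-20}\delta\lambda$, then $\cL_r\chi(D)w$ is a quadratic expression of size $\delta^{-11}\lambda/r$ at frequency $\lambda$. Its output frequencies lie within $8r$ of the support of $\chi$.
\end{lem}

\begin{proof}
We have $\cL_r\chi(D)w=\chi(D)\cN+\cT_r\chi(D)w$. Let $\cN_{\mu_1\mu_2}$ be the part of $\cN$ whose inputs are $w_{\mu_1}$ and $w_{\mu_2}$. If $\mu_1\simeq\mu_2$, then $P_\lambda\cN_{\mu_1\mu_2}$ has size $1$ by inspection.

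Let $\mu_1\ll\mu_2\simeq\lambda$. By \eqref{uc}, the terms containing $u_{\mu_2}$ or $\theta_{\mu_1}$ have size $1$, apart from $iu_{\mu_1}\cdot\nabla\theta_{\mu_2}$ and the two terms $\Lambda(u_{\mu_1}\cdot\nabla c_{\mu_2})$, $\Lambda(c_{\mu_1}\theta_{\mu_2})$ discussed next. In these two terms and in $\Lambda^2(c_{\mu_1}c_{\mu_2})$, moving $\Lambda$ past the low frequency factor produces commutators of size $1$. What is left is
\begin{equation*}
-u_{\mu_1}\cdot\nabla w_{\mu_2}-\tfrac12c_{\mu_1}\Lambda\theta_{\mu_2}-\tfrac i2c_{\mu_1}\Lambda^2c_{\mu_2}=-\big(u_{\mu_1}\cdot\nabla+\tfrac i2c_{\mu_1}\Lambda\big)w_{\mu_2}.
\end{equation*}
Hence $\cN_{\mu_1\mu_2}=-\cT[w_{\mu_1}]w_{\mu_2}$ up to terms of size $1$. The main term has size $\lambda/\mu_1$, which is enough when $\mu_1>r$. When $\mu_1\le r$, it combines with $\cT_r\chi(D)w$ into $[\cT[w_{\mu_1}],\chi(D)]w_{\mu_2}$, and $\chi(\xi+\eta)-\chi(\xi)$ contributes a factor $\delta^{-11}\mu_1/\lambda$.
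\end{proof}

Let $m_\lambda=\lambda^{d/2-1}$ for $\lambda\le1$, and $m_\lambda=\lambda^{s-1}$ for $\lambda>1$. An \emph{envelope} is a positive sequence $(a_\lambda)$ such that
\begin{equation}\label{env}
\frac{m_\lambda a_\lambda}{m_\mu a_\mu}\le\max\Big(\frac\lambda\mu,\frac\mu\lambda\Big)^{1/4},\qquad\sum_{\lambda\le1}m_\lambda a_\lambda+\Big(\sum_{\lambda>1}m_\lambda^2a_\lambda^2\Big)^{1/2}\lesssim\eps .
\end{equation}
With $N_3=3$ and $N_2=71$, we associate to it
\begin{equation*}
\eps_\nu=\nu^{\frac d2-1}\jb{\nu}^{N_d}a_\nu,\qquad b_\lambda=\sup_{\mu\ge\lambda}a_\mu,\qquad\gamma(\nu,\lambda)=\min(\ul\nu/\ul\lambda,\ul\lambda/\ul\nu)^{1/2}.
\end{equation*}
For $\nu\le1$ we have $\eps_\nu\simeq m_\nu a_\nu$. For $\nu\ge1$, the assumption on $s$ gives $\jb{\nu}^4\eps_\nu\lesssim\nu^{-1/2}m_\nu a_\nu$. Therefore
\begin{equation}\label{sum1}
\sum_\nu\jb{\nu}^4\eps_\nu\lesssim\eps,\qquad\sum_\nu\jb{\nu}^4\gamma(\nu,\lambda)\eps_\nu\lesssim\eps_{\ul\lambda}.
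\end{equation}
If $d=3$ or $\lambda\ge1$, then $b_\lambda\simeq a_\lambda$. Otherwise $b_\lambda\lesssim\eps$ and $\eps_\lambda\simeq a_\lambda$. In all cases,
\begin{equation}\label{sum2}
b_\lambda\lesssim\ul\lambda^{-1/4}a_\lambda,\qquad\eps_{\ul\lambda}b_\lambda\lesssim\eps a_\lambda .
\end{equation}

We can now define the main norm, which depends on the solution $w$. Say that $\nu$ and $\lambda$ are \emph{separated} if $\mu=\min(\nu,\lambda)\ll L=\max(\nu,\lambda)$ and, when $d=3$, also $\mu\le1$. Let
\begin{equation}\label{Y}
\|g\|_{Y_\lambda}=\|g\|_{L^\infty L^2}+\jb{\lambda}^{-3}\|g\|_{L^qL^p}+\sup_{\nu,\sigma}\frac{\ul L^{1/2}\,\cD_\sigma(w_\nu,g)}{\sigma^{(d-1)/2}\jb{\mu}^{65}a_\nu},
\end{equation}
where $\nu$ is separated from $\lambda$ and $\sigma\le\ul\mu$. This norm has three elementary properties.
\begin{itemize}
\item[(Y1)] It is monotone in $|g|$ and invariant under space translations.
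\item[(Y2)] It changes by a bounded factor under composition with $x\mapsto x+\Xi(t,x)$, if $\|\Xi\|_{L^\infty W^{1,\infty}}\le1/2$. Indeed $\phi_\sigma(x+O(1))\simeq\phi_\sigma(x)$ for $\sigma\le1$.
\item[(Y3)] For disjoint time intervals $I_j$, $\|\sum_j1_{I_j}g_j\|_{Y_\lambda}^2\lesssim\sum_j\|g_j\|_{Y_\lambda}^2$.
\end{itemize}

A solution is called \emph{smooth} if $(n,u,E)\in C([0,T];H^k)$ for all $k$. In Section \ref{end} we deduce Theorem \ref{Main} from the following a priori estimate.

\begin{prop}\label{MainProp}
There exists $C_0\ge1$ with the following property. Let $M\ge1$, and let $\eps$ be small enough in terms of $M$. If $(a_\lambda)$ is an envelope and a smooth solution on $[0,T]$ satisfies
\begin{equation}\label{boot}
\|w_\lambda(0)\|_{L^2}\le a_\lambda,\qquad\|w_\lambda\|_{Y_\lambda}\le Ma_\lambda\qquad\text{for all }\lambda,
\end{equation}
then $\|w_\lambda\|_{Y_\lambda}\le C_0a_\lambda$ for all $\lambda$. The constants do not depend on $T$.
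\end{prop}

\section{Proof of Proposition \ref{MainProp}}

We assume \eqref{boot} throughout this section. The constants in $\lesssim_M$ may depend on $M$, and those in $\lesssim$ may not. We take $\eps$ so small that $C_M\eps$ is below any given absolute constant. We use three auxiliary norms:
\begin{gather*}
\|F\|_{Y_\lambda^*}=\sup_{\|g\|_{Y_\lambda}\le1}\|Fg\|_{L^1_{t,x}},\qquad\|A\|_{\cP_\lambda}=\sup_{\|g\|_{Y_\lambda}\le1}\|Ag^2\|_{L^1_{t,x}},\\
\|B\|_{\cE_\lambda}=\|B\|_{L^\infty L^2}+\ul\lambda^{1/4}\|B\|_{L^2L^2}.
\end{gather*}
If $B$ is localized at $\lambda$, then Bernstein's inequality and \eqref{Dtriv} give, for $\sigma\le\ul\lambda$,
\begin{equation}\label{err}
\|B\|_{L^qL^p}\lesssim\jb{\lambda}\|B\|_{\cE_\lambda},\qquad\cD_\sigma(f,B)\le\sigma^{\frac{d-1}2}\|f\|_{L^\infty L^2}\|B\|_{\cE_\lambda}.
\end{equation}
In particular $\|B\|_{Y_\lambda}\lesssim_M\|B\|_{\cE_\lambda}$.

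\subsection{Consequences of the bootstrap assumption}

\begin{lem}\label{bil}
Let $\|g\|_{Y_\lambda}\le1$. Then
\begin{align}
\cD(w_\nu,g)&\lesssim_M\min(1,\ul\nu/\ul\lambda)^{1/2}\eps_\nu,\label{b1}\\
\cD(w_\nu,g)&\lesssim_M\gamma(\nu,\lambda)\eps_\nu&&\text{if $g$ is localized at $\lambda$},\label{b2}\\
\cD_\sigma(w_\nu,g)&\lesssim_M(\sigma/\ul\lambda)^{1/2}\eps_\nu&&\text{if $\nu\ll\lambda$ or $d=3$}.\label{b3}
\end{align}
\end{lem}

\begin{proof}
Suppose first that $\nu<\lambda$ are separated. Then \eqref{b1} follows from \eqref{Y} and \eqref{Dloc}. The bound \eqref{b3} follows from \eqref{Y} if $\sigma\le\ul\nu$, and from \eqref{b1} otherwise.

In all other cases $\nu\gtrsim\ul\lambda$. If $d=2$, then in fact $\nu\gtrsim\lambda$, and $\cD(w_\nu,g)\le\|w_\nu\|_{L^4}\|g\|_{L^4}\lesssim_M\jb{\nu}^6a_\nu$. If $d=3$, we put $g$ in $L^\infty L^2$ and use
\begin{equation*}
\|w_\nu\|_{L^2L^\infty}\lesssim\nu^{1/2}\|w_\nu\|_{L^2L^6}\lesssim_M\eps_\nu,\qquad\|\phi_\sigma*|w_\nu|^2\|_{L^\infty}\lesssim\sigma\|w_\nu\|_{L^6}^2.
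\end{equation*}
This proves \eqref{b1} and \eqref{b3}. Finally, \eqref{b2} improves on \eqref{b1} only when $\lambda\le1$ and $\lambda\ll\nu$. It then follows from \eqref{Y} and \eqref{Dloc}, the latter applied to $g$.
\end{proof}

\begin{lem}\label{sing}
Let $f\prec w_\nu w_{\nu'}$. Let $m$ be supported in $\{|\xi|\le\varrho\}$ with $\varrho\lesssim\ul\lambda$, and satisfy $|\partial^\alpha m|\lesssim|\xi|^{-|\alpha|}$ for $|\alpha|\le d+1$. Then
\begin{equation*}
\|m(D)f\|_{\cP_\lambda}\lesssim_M\eps_\nu\eps_{\nu'}.
\end{equation*}
If $\nu,\nu'\ll\lambda$, the right-hand side may be multiplied by $\varrho/\ul\lambda$.
\end{lem}

\begin{proof}
Since $|P_\sigma m(D)f|\lesssim\phi_\sigma*|f|$, the Cauchy-Schwarz inequality gives
\begin{equation*}
\|g^2m(D)f\|_{L^1}\lesssim\sum_{\sigma\le2\varrho}\cD_\sigma(w_\nu,g)\cD_\sigma(w_{\nu'},g).
\end{equation*}
If \eqref{b3} applies to one or both factors, we sum a geometric series, using \eqref{b1} for any remaining factor. Otherwise $d=2$ and $\nu,\nu'\gtrsim\lambda$. In that case Plancherel's theorem bounds the left-hand side by $\|w_\nu\|_{L^4}\|w_{\nu'}\|_{L^4}\|g\|_{L^4}^2\lesssim_M\eps_\nu\eps_{\nu'}$.
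\end{proof}

\subsection{The normal form}

\begin{lem}\label{NF}
Let $G$ be a quadratic expression of size $\Gamma$ at frequency $\lambda$, and let $r\ll\lambda$. There exists $B$, with the same output frequencies as $G$, such that $\cL_rB=G+F$ and
\begin{gather}
\|(G,B)\|_{L^2L^2}\lesssim_M\Gamma\eps b_\lambda,\qquad\|B\|_{\cE_\lambda}\lesssim_M\Gamma\eps a_\lambda,\label{NF1}\\
\|F\|_{Y_\lambda^*}\lesssim_M\Gamma\frac\lambda r\,\eps^2a_\lambda.\label{NF2}
\end{gather}
\end{lem}

\begin{proof}
We may take $\Gamma=1$. Define $B$ by replacing each symbol $m$ in \eqref{quad} by $im/\Phi$, where
\begin{equation}\label{phase}
\Phi=\iota_1\Lambda(\xi_1)+\iota_2\Lambda(\xi_2)+\iota_3\Lambda(\xi_3),\qquad\iota_3=-.
\end{equation}
By Lemma \ref{kernel}, the terms of $G$ and $B$ are $\prec\jb{\mu_1}^3w_{\mu_1}w_{\mu_2}$. So \eqref{b1} and \eqref{sum1} give
\begin{equation*}
\|(G,B)\|_{L^2L^2}\lesssim_M\sum\jb{\mu_1}^3\eps_{\mu_1}a_{\mu_2}\lesssim\eps b_\lambda.
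\end{equation*}
Bernstein's inequality, applied to the lower input or to the output, gives
\begin{equation}\label{Bsup}
\|B\|_{L^\infty L^2}\lesssim_M\sum\jb{\mu_1}^3\min(\mu_1,\lambda)^{d/2}a_{\mu_1}a_{\mu_2}\lesssim\eps\ul\lambda b_\lambda.
\end{equation}
Together with \eqref{sum2}, this proves \eqref{NF1}.

Since $F=\tilde P_\lambda F$, by (Y1) it is enough for \eqref{NF2} to bound $\int\jb{F,g}\,dt$ when $g$ is localized at $\lambda$ and $\|g\|_{Y_\lambda}\le1$. Put $r_\mu=2^{-20}\mu$ and $G_\mu=\cL_{r_\mu}w_\mu$. By Lemma \ref{para}, $G_\mu$ is a quadratic expression of size $1$, so $\|G_\mu\|_{L^2L^2}\lesssim_M\eps b_\mu$.

For a given term of $B$, let
\begin{equation*}
\Omega(f_1,f_2,f_3)=\int T_{im/\Phi}[f_1,f_2]f_3\,dx,\qquad(f_1,f_2,f_3)=(w_{\mu_1}^{\iota_1},w_{\mu_2}^{\iota_2},\bar g).
\end{equation*}
Let $\Omega_j^\sigma$ be the value of $\Omega$ when $f_j$ is replaced by $\cT^{\iota_j}[w_\sigma]f_j$, and set $(r^1,r^2,r^3)=(r_{\mu_1},r_{\mu_2},r)$. Since $\cT_r$ is skew-adjoint, this term contributes to $\jb{F,g}$ the quantity
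\begin{equation}\label{F}
-\sum_{j=1}^3\sum_{\sigma\le r^j}\Omega_j^\sigma+\Omega(f_1,G_{\mu_2}^{\iota_2},f_3)+\Omega(G_{\mu_1}^{\iota_1},f_2,f_3).
\end{equation}
We will use repeatedly that, by \eqref{sum1} and \eqref{sum2},
\begin{equation}\label{master}
\sum_{\mu_1\le\mu_2}\jb{\mu_1}^4\gamma(\mu_1,\lambda)\eps_{\mu_1}b_{\mu_2}\lesssim\eps_{\ul\lambda}b_\lambda\lesssim\eps a_\lambda,
\end{equation}
where the sum runs over the pairs occurring in \eqref{quad}.

\medskip

For the first term in \eqref{F}, fix $\sigma$, and add and subtract those $\Omega^\sigma_j$ for which $\sigma>r^j$. By Lemma \ref{leib}, the result is
\begin{equation*}
\prec\frac\lambda r\jb{\mu_1}^4\int w_\sigma w_{\mu_1}w_{\mu_2}g .
\end{equation*}
After integration in time, the last integral is at most
\begin{equation*}
\cD(w_\sigma,w_{\mu_2})\cD(w_{\mu_1},g)\lesssim_M\eps_\sigma a_{\mu_2}\gamma(\mu_1,\lambda)\eps_{\mu_1}.
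\end{equation*}
We sum using \eqref{sum1} and \eqref{master}.

The time integral of the second term is at most $C\jb{\mu_1}^3\|G_{\mu_2}\|_{L^2L^2}\cD(w_{\mu_1},g)$, and \eqref{master} applies again. By symmetry, the same argument covers the third term when $\mu_1\simeq\mu_2$.

\medskip

There remains the third term for $\mu_1\ll\lambda\simeq\mu_2$. We expand $G_{\mu_1}$ according to its input frequencies $\nu_1\le\nu_2$; note that $\mu_1\lesssim\nu_2$.

Consider first the terms with $\mu_1\ge1$ or $\nu_2<2^{20}\mu_1$. For a given $\nu_2$ there are $O(\log(2+\nu_2))$ such values of $\mu_1$. These terms therefore contribute at most
\begin{equation*}
C\sum_{\mu_2\simeq\lambda}\sum_{\nu_1,\nu_2}\jb{\nu_2}^4\cD(w_{\nu_1},w_{\mu_2})\cD(w_{\nu_2},g)\lesssim_M\eps^2a_\lambda.
\end{equation*}

In the other terms, $\mu_1<1$ and $\mu_1\ll\nu_2\simeq\nu_1$. The corresponding part of $G_{\mu_1}$ is $P_{\mu_1}\cN_{\nu_1\nu_2}$. By \eqref{eqw}, $\cN_{\nu_1\nu_2}$ is a finite sum of terms $\Lambda^lf$ with $0\le l\le2$ and $f\prec w_{\nu_1}w_{\nu_2}$. We fix $\nu_1,\nu_2,\mu_2$ and the signs, and sum over $\mu_1$ \emph{before} taking absolute values. Inverting the Fourier transform in $\xi_2$,
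\begin{equation*}
\sum_{\mu_1}T_{im/\Phi}[P_{\mu_1}\Lambda^lf^{\iota_1},f_2](x)=\int\big(m_k(D)f^{\iota_1}\big)(x)\,f_2(x-k)\,dk.
\end{equation*}
By Lemma \ref{kernel}, each $m/\Phi$ here is a symbol of size $1$. Hence $m_k$ is supported in $\{|\eta|\lesssim\ul\lambda\}$, and
\begin{equation*}
|\partial^\alpha m_k(\eta)|\lesssim\phi_\lambda(k)|\eta|^{-|\alpha|},\qquad|\alpha|\le d+1.
\end{equation*}
By Cauchy-Schwarz and Lemma \ref{sing}, used in $\cP_{\mu_2}$ and in $\cP_\lambda$, the contribution is $\lesssim_M\eps_{\nu_1}\eps_{\nu_2}a_\lambda$. Summing over $\nu_1,\nu_2$ completes the proof.
\end{proof}

The energy estimate follows at once. Apply Lemma \ref{NF} to $G=\cL_rw_\lambda$ with $r=2^{-20}\lambda$, and let $Z=w_\lambda-B$. Then $\cL_rZ=-F$, so that
\begin{equation*}
\|Z(t)\|_{L^2}^2\le\|Z(0)\|_{L^2}^2+2\|F\|_{Y_\lambda^*}\|Z\|_{Y_\lambda}.
\end{equation*}
As $\|Z\|_{Y_\lambda}\lesssim_Ma_\lambda$, we obtain
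\begin{equation}\label{energy}
\|w_\lambda\|_{L^\infty L^2}\lesssim a_\lambda.
\end{equation}

\subsection{The oscillating frame}

Given $r$, define
\begin{equation*}
X=P_{\le r}E,\qquad\kappa(t,x)=x+X(t,x),\qquad V=(\partial_t+u_{\le r}\cdot\nabla)\kappa.
\end{equation*}
Since $\partial_tE=-u-\nabla\Delta^{-1}\dv(nu)$, the linear terms in $V$ cancel:
\begin{equation}\label{V}
V=\sum_j\big(u^j_{\le r}A_jn-A_j(u^jn)\big),\qquad A_j=P_{\le r}\nabla\Delta^{-1}\partial_j.
\end{equation}
We write $X=X_1+X_2$ according to the splitting $n=c+c^2/4$.

\begin{lem}\label{frame}
For every $r$,
\begin{equation}\label{fr1}
\ul r^{-1}\|V\|_{L^\infty_{t,x}}+\|(X,\nabla X,c_{\le r})\|_{L^\infty_{t,x}}\lesssim_M\eps,
\end{equation}
and, if $d=2$,
\begin{equation}\label{fr2}
\|(V,\nabla X,c_{\le r})\|_{L^4L^\infty}\lesssim_M\eps.
\end{equation}
If $r=2^{-20}\ul\lambda$, then
\begin{equation}\label{fr3}
\ul\lambda\|V\|_{\cP_\lambda}+\|\nabla X_2\|_{\cP_\lambda}+\big\||\nabla X|^2\big\|_{\cP_\lambda}\lesssim_M\eps^2.
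\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal B=\dot B^{d/2-1}_{2,1}\cap\dot B^{d/2}_{2,1}$. Both $\|c\|_{\mathcal B}$ and $\|u\|_{\dot B^{d/2}_{2,1}}$ are $\lesssim_M\eps$. By \eqref{product}, so are $\|n\|_{\mathcal B}$ and $\|nu\|_{\mathcal B}$. Since $\|A_jf\|_{L^\infty}\lesssim\ul r\|f\|_{\mathcal B}$, we get \eqref{fr1}.

For $d=2$ we have $\sum_\sigma\|f_\sigma\|_{L^\infty}\lesssim\|f\|_{W^{1,4}}$. Moreover $\|c\|_{L^4W^{1,4}}$ and $\|(c,u)\|_{L^\infty W^{1,\infty}}$ are $\lesssim_M\eps$. This gives \eqref{fr2}.

We turn to \eqref{fr3}. Lemma \ref{sing} controls $\nabla X_2$. It also controls the contribution of $c^2/4$ to \eqref{V}, since $u$ is bounded. Next, $|\nabla X|^2\lesssim|\nabla X_1|^2+|\nabla X_2|$, and \eqref{b1} controls $|\nabla X_1|^2$. It remains to show that the contribution of each pair $(u_\nu,c_{\nu'})$ to \eqref{V} has $\cP_\lambda$ norm $\lesssim_M\ul\lambda^{-1}\eps_\nu\eps_{\nu'}$. There are three cases.
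\begin{itemize}
\item If $\nu\gtrsim r$, this follows from $u_\nu\prec\ul\lambda^{-1}w_\nu$, \eqref{b1} and Lemma \ref{sing}.
\item If $\nu\ll r$ and $\nu'\le2^{20}\nu$, we again bound the two terms of \eqref{V} separately. The factor $\nu^{-1}$ coming from $u_\nu$ is compensated by a factor $\nu/\ul\lambda$. For the first term it comes from \eqref{b1}, and for the second from Lemma \ref{sing} with $\varrho\simeq\nu$.
\item If $\nu\ll r$ and $\nu\ll\nu'$, the contribution is $\sum_j[u^j_\nu,A_j]c_{\nu'}$. It vanishes unless $\nu'\lesssim r$, and it is $\prec(\nu')^{-1}w_\nu w_{\nu'}$. Now \eqref{b1} supplies the factor $(\nu\nu')^{1/2}/\ul\lambda$.\qedhere
\end{itemize}
\end{proof}

\subsection{The interaction estimate}

Fix a separated pair $\mu\ll L$, and let $\delta=\delta_0\jb{\mu}^{-2}$, where the small absolute constant $\delta_0$ is chosen below. A \emph{packet} at frequency $\lambda\in\{\mu,L\}$ is a function $Z$, localized at $\lambda$, whose spectrum lies in a ball of radius $2\delta\lambda$. It comes with an operator $\cL$, which is either $\partial_t+i\Lambda$ or $\cL_r$ for some $r\ll\lambda$. We set
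\begin{equation*}
\|Z\|_{\rm pk}^2=\|Z\|_{L^\infty L^2}^2+\|\bar Z\,\cL Z\|_{L^1_{t,x}}.
\end{equation*}

\begin{lem}\label{inter}
If $f$ and $g$ are packets at frequencies $\mu$ and $L$, then for $\sigma\le1$
\begin{equation*}
\cD_\sigma(f,g)\lesssim\sigma^{\frac{d-1}2}\ul L^{-1/2}\jb{\mu}^5\|f\|_{\rm pk}\|g\|_{\rm pk}.
\end{equation*}
\end{lem}

\begin{proof}
Normalize $\|f\|_{\rm pk}=\|g\|_{\rm pk}=1$. For a packet $Z$, let $v_Z$ be the value of $\nabla\Lambda$ at the center $\xi_0$ of its ball. Put $e=v_g/|v_g|$. Since $|\nabla\Lambda(\xi)|=|\xi|/\jb{\xi}$ has radial derivative $\jb{\xi}^{-3}$,
\begin{equation}\label{gap}
(v_g-v_f)\cdot e\ge|v_g|-|v_f|\gtrsim\ul L\jb{\mu}^{-2}.
\end{equation}

Let $\omega(y)=\jb{y}^{-2}$ and $\Theta(y)=\int_{-\infty}^y\omega$. For a packet $Z$ at frequency $\lambda$, let $\kappa$ be the frame associated with its operator, with $\kappa(t,x)=x$ if $\cL=\partial_t+i\Lambda$. Set
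\begin{equation*}
\fm_Z(t,y)=\int\omega(e\cdot\kappa-y)|Z|^2dx,\qquad\fn_Z(t,y)=\int_y^\infty\fm_Z=\int\beta|Z|^2dx,
\end{equation*}
where $\beta=\Theta(e\cdot\kappa-y)$. By \eqref{fr1}, $\omega(e\cdot\kappa-y)\simeq\omega(e\cdot x-y)$. We claim that
\begin{equation}\label{flux}
\big|\partial_t\fn_Z-(v_Z\cdot e)\fm_Z\big|\lesssim\ul\lambda\big(\delta+\alpha_Z(t)\big)\fm_Z^*+\|\bar Z\cL Z(t)\|_{L^1_x}.
\end{equation}
Here $\fm_Z^*$ is an average of translates of $\fm_Z$ in $y$, with weights independent of $t$, and the constant does not depend on $\delta_0$. The coefficient is
\begin{equation*}
\alpha_Z=\ul\lambda^{-1}\|V\|_{L^\infty}+\|\nabla X\|_{L^\infty}+\|c_{\le r}\|_{L^\infty},
\end{equation*}
with $\alpha_Z=0$ when $\cL=\partial_t+i\Lambda$. In that case all terms involving $\cT_r$, $X$ or $V$ below are absent.

By skew-adjointness,
\begin{equation*}
\partial_t\fn_Z=\jb{(\partial_t\beta+[i\Lambda+\cT_r,\beta])Z,Z}+2\operatorname{Re}\jb{\beta\cL Z,Z}.
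\end{equation*}
The transport part is $(\partial_t+u_{\le r}\cdot\nabla)\beta=(e\cdot V)\,\omega(e\cdot\kappa-y)$, which is acceptable.

For the other parts, let $\ell(D)$ be a multiplier with kernel $\mathsf k$. We have
\begin{equation*}
|\beta(x-h)-\beta(x)|\lesssim|h|\int_0^1\omega(e\cdot(x-\tau h)-y)\,d\tau.
\end{equation*}
Hence, whenever $|Z_1|,|Z_2|\le|Z|$,
\begin{equation}\label{comm}
|\jb{[\ell(D),\beta]Z_1,Z_2}|\lesssim\big\||h|\mathsf k\big\|_{L^1}\fm_Z^*.
\end{equation}
The left-hand side depends only on the values of $\ell$ on the spectra of $Z_1$ and $Z_2$.

On the spectrum of $Z$, write $\Lambda=\Lambda(\xi_0)+v_Z\cdot(\xi-\xi_0)+\ell$, where $\ell$ is the Taylor remainder, cut off to the double ball. The affine part gives $(v_Z\cdot e)\fm_Z+O(\ul\lambda\|\nabla X\|_{L^\infty}\fm_Z)$. As $|\nabla^j\ell|\lesssim(\delta\lambda)^{2-j}\jb{\lambda}^{-1}$, the remainder has $\||h|\mathsf k\|_{L^1}\lesssim\delta\ul\lambda$. Finally, in $[c_{\le r}\Lambda+\Lambda c_{\le r},\beta]$ we may replace $\Lambda$ by a truncation of $\Lambda-1$ to frequencies $\simeq\lambda$, for which $\||h|\mathsf k\|_{L^1}\lesssim\ul\lambda$. With \eqref{comm}, this proves \eqref{flux}.

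\medskip

Now let
\begin{equation*}
I(t)=\int\fn_g(t,y+y_0)\fm_f(t,y)\,dy,\qquad J=\sup_{y_0}\iint\fm_g(t,y+y_0)\fm_f(t,y)\,dy\,dt.
\end{equation*}
We have $|I|\lesssim1$. Also, the inner integral in $J$ is $\lesssim1$ for each $t$, so $J$ is finite. Integrating by parts in $y$,
\begin{equation*}
I'=\int\big(\partial_t\fn_g(y+y_0)\,\fm_f(y)-\fm_g(y+y_0)\,\partial_t\fn_f(y)\big)dy+\pi^2\|g\|_{L^2}^2\frac d{dt}\|f\|_{L^2}^2.
\end{equation*}
Let $\mathcal I$ be the set of times at which $\alpha_f+\alpha_g>\delta$. If $\mu\le1$, it is empty by \eqref{fr1}. If $\mu>1$, then $d=2$, and \eqref{fr2} gives $|\mathcal I|\lesssim\delta^{-4}$. We integrate $I'$ in time, using \eqref{gap} and \eqref{flux}. On $\mathcal I$ we bound the errors by means of the trivial estimate on the inner integral. This gives
\begin{equation*}
\ul L\jb{\mu}^{-2}J\lesssim1+\ul L\,\delta J+|\mathcal I|.
\end{equation*}
We fix $\delta_0$ so that the second term on the right can be absorbed. Then $J\lesssim\ul L^{-1}\jb{\mu}^{10}$.

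To conclude, let $\omega_\sigma(y)=\sigma\omega(\sigma y)$. Then $\phi_\sigma(x)\le\sigma^{d-1}\omega_\sigma(e\cdot x)$, and $\omega_\sigma\lesssim\omega_\sigma*\omega*\omega$ for $\sigma\le1$. Hence $\cD_\sigma(f,g)^2\lesssim\sigma^{d-1}J$.
\end{proof}

We apply this to the solution. For $\lambda\in\{\mu,L\}$, split the symbol of $P_\lambda$ into $O(\delta^{-d})$ pieces $\chi$ as in Lemma \ref{para}, and take $r\simeq\delta\lambda$ as allowed there. Lemma \ref{NF}, with $\Gamma\simeq\delta^{-12}$, gives $\chi(D)w=Z+B$ with $\cL_rZ=-F$ and
\begin{equation*}
\|B\|_{\cE_\lambda}\lesssim_M\delta^{-12}\eps a_\lambda,\qquad\|F\|_{Y_\lambda^*}\lesssim_M\delta^{-13}\eps^2a_\lambda,\qquad\|Z\|_{Y_\lambda}\lesssim_M\delta^{-12}a_\lambda.
\end{equation*}
In view of \eqref{energy}, $Z$ is a packet with $\|Z\|_{\rm pk}\lesssim\delta^{-13}a_\lambda$. We use Lemma \ref{inter} for each pair of packets, and \eqref{err} for the terms involving some $B$. When $d=2$ the total loss is $\delta^{-30}\jb{\mu}^5\simeq\jb{\mu}^{65}$, and when $d=3$ we have $\delta\simeq1$. Thus
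\begin{equation}\label{ww}
\cD_\sigma(w_\mu,w_L)\lesssim\sigma^{\frac{d-1}2}\ul L^{-1/2}\jb{\mu}^{65}a_\mu a_L,\qquad\sigma\le\ul\mu.
\end{equation}

The same argument applies if one of the two functions is replaced by a solution of $(\partial_t+i\Lambda)\zeta=H$ localized at $\lambda$. Indeed, by \eqref{Str} and H\"older's inequality, each piece of $\zeta$ is a packet whose norm is bounded by the right-hand side of \eqref{Str}. Therefore, for any $t_0\in[0,T]$,
\begin{equation}\label{zeta}
\|\zeta\|_{Y_\lambda}\lesssim\|\zeta(t_0)\|_{L^2}+\jb{\lambda}\|H\|_{L^{q'}L^{p'}}.
\end{equation}

\subsection{The Strichartz estimate}\label{SecStr}

Here we can afford to lose derivatives. Fix $\lambda$ and take $r=2^{-20}\ul\lambda$. Let $\zeta$ be as in \eqref{zeta}, and let $z=\zeta\circ\kappa$. By (Y2), $\|z\|_{Y_\lambda}\lesssim\|\zeta\|_{Y_\lambda}$. We claim that
\begin{equation}\label{eqz}
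(\partial_t+u_{\le r}\cdot\nabla+i\Lambda_\lambda)z=H\circ\kappa+i\mathcal Cz+R,\qquad\mathcal C=\sum_j[\Lambda_\lambda,X_1^j]\partial_j,
\end{equation}
with
\begin{equation}\label{R}
\|R\|_{Y_\lambda^*}\lesssim_M\jb{\lambda}\eps^2\|\zeta\|_{Y_\lambda}.
\end{equation}

First, $(\partial_t+u_{\le r}\cdot\nabla)z=(\partial_t\zeta)\circ\kappa+V\cdot(\nabla\zeta)\circ\kappa$. The last term satisfies \eqref{R}, by \eqref{fr3} and $\lambda/\ul\lambda\simeq\jb{\lambda}$. Next, with $W=X(x-h)-X(x)$,
\begin{equation*}
\Lambda_\lambda z-(\Lambda\zeta)\circ\kappa=\int\mathsf k_\lambda(h)\big[\zeta(\kappa(x-h))-\zeta(\kappa(x-h)-W)\big]dh.
\end{equation*}
We expand the bracket to first order in $W$. In the linear term we replace $(\nabla\zeta)\circ\kappa$ by $\nabla z$, and $X$ by $X_1$ in $W$. This produces $\mathcal Cz$. The three errors are bounded by averages of functions
\begin{equation*}
C\jb{\lambda}\big(|\nabla X|^2+|\nabla X_2|\big)(x+h')\,|\zeta_1(x)|.
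\end{equation*}
Here $\zeta_1$ is $\lambda^{-1}\nabla\zeta$ or $\lambda^{-2}\nabla^2\zeta$, composed with a map $x\mapsto x-h+(1-\tau)X(x-h)+\tau X(x)$, $0\le\tau\le1$. By (Y1) and (Y2), $\|\zeta_1\|_{Y_\lambda}\lesssim\|\zeta\|_{Y_\lambda}$. So \eqref{R} follows from \eqref{fr3}.

Let $\cK$ be the adjoint of $\cT_r-u_{\le r}\cdot\nabla+i\mathcal C$. For $Z$ localized at $\lambda$, \eqref{eqz} gives
\begin{equation}\label{dual}
\frac d{dt}\jb{Z,z}=\jb{(\cL_r+\cK)Z,z}+\jb{Z,H\circ\kappa+R}.
\end{equation}
At frequency $\lambda$, $\cK Z$ is a sum over $\sigma\le r$ of pseudo-products of $w_\sigma^\pm$ and $Z$, with symbols of size $\jb{\lambda}$. Since $\lambda/r\simeq\jb{\lambda}$, the function $G=(\cL_r+\cK)w_\lambda$ is a quadratic expression of size $\jb{\lambda}$. Let $B$ and $F$ be given by Lemma \ref{NF}, and take $Z=w_\lambda-B$. Then
\begin{equation*}
(\cL_r+\cK)Z=-F-\cK B,\qquad\|Z\|_{Y_\lambda}\lesssim_M\jb{\lambda}a_\lambda,\qquad\|F\|_{Y_\lambda^*}\lesssim_M\jb{\lambda}^2\eps^2a_\lambda.
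\end{equation*}
By \eqref{b1}, \eqref{NF1}, \eqref{sum1} and \eqref{sum2}, we also have
\begin{equation*}
\|\cK B\|_{Y_\lambda^*}\lesssim_M\jb{\lambda}\sum_{\sigma\le r}\gamma(\sigma,\lambda)\eps_\sigma\|B\|_{L^2L^2}\lesssim_M\jb{\lambda}^2\eps^2a_\lambda.
\end{equation*}
Inserting these bounds in \eqref{dual}, we find
\begin{equation}\label{key}
\int_0^T\Big|\frac d{dt}\jb{Z,z}-\jb{Z,H\circ\kappa}\Big|\,dt\lesssim_M\jb{\lambda}^2\eps^2a_\lambda\|\zeta\|_{Y_\lambda}.
\end{equation}
Choose $\zeta(T)=0$. Since $\|Z(0)\|_{L^2}\lesssim\jb{\lambda}a_\lambda$, it follows from \eqref{zeta} that, for all $H$ localized at $\lambda$,
\begin{equation}\label{dualS}
\Big|\int_0^T\jb{Z,H\circ\kappa}\,dt\Big|\lesssim\jb{\lambda}^3a_\lambda\|H\|_{L^{q'}L^{p'}}.
\end{equation}

To estimate $\|Z\|_{L^qL^p}$, it suffices to test $Z$ against functions $g\in L^{q'}L^{p'}$ with $\tilde P_\lambda g=g$. Take $H=\tilde P_\lambda(g\circ\kappa^{-1})$. If $\mathsf p$ is the kernel of $\tilde P_\lambda$, then
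\begin{equation*}
H\circ\kappa-g=\int\mathsf p(h)\big[g(\kappa^{-1}(\kappa(x)-h))-g(x-h)\big]dh.
\end{equation*}
The two arguments of $g$ differ by $O(\|\nabla X\|_{L^\infty}|h|)$, and their convex combinations are uniformly bi-Lipschitz in $x$. Hence
\begin{equation*}
\|H\circ\kappa-g\|_{L^{p'}}\lesssim\|\nabla X\|_{L^\infty}\lambda^{-1}\|\nabla g\|_{L^{p'}}\lesssim_M\eps\|g\|_{L^{p'}}.
\end{equation*}
So \eqref{dualS} gives $\|Z\|_{L^qL^p}\le C\jb{\lambda}^3a_\lambda+C_M\eps\|Z\|_{L^qL^p}$. We absorb the last term and bound $B$ by \eqref{err}, to get
\begin{equation}\label{strich}
\|w_\lambda\|_{L^qL^p}\lesssim\jb{\lambda}^3a_\lambda.
\end{equation}

The constants in \eqref{energy}, \eqref{ww} and \eqref{strich} do not depend on $M$. This proves Proposition \ref{MainProp}.\qed

\section{Proof of Theorem \ref{Main}}\label{end}

\subsection{Differences of solutions}

By \eqref{product}, $\cH^s$ is an algebra. Thus $n\mapsto c$ is analytic near $0$ in $\cH^s$, and \eqref{data} gives $\|w(0)\|_{\cH^{s-1}}\lesssim\eps$.

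Let $w,w'\in C([0,T];\cH^{s-1})$ solve \eqref{eqw}, and put $f=w-w'$, $\tilde w=(w+w')/2$. Polarizing the proof of Lemma \ref{para}, we see that $(\partial_t+i\Lambda+\cT[\tilde w_{\le2^{-20}\lambda}])f_\lambda$ is a sum of pseudo-products of $\tilde w^\pm$ and $f^\pm$. They have size $1$, except for those involving $f_\mu$ and $\tilde w_{\lambda'}$ with $\mu\ll\lambda'\simeq\lambda$, which have size $\lambda/\mu$. The $L^2$ energy estimate and Bernstein's inequality give
\begin{multline*}
\frac d{dt}\|f_\lambda\|_{L^2}\lesssim\|\tilde w\|_{\dot B^{d/2}_{2,1}}\sum_{\lambda'\simeq\lambda}\|f_{\lambda'}\|_{L^2}+\|f\|_{\dot B^{d/2-1}_{2,1}}\sum_{\lambda'\simeq\lambda}\lambda\|\tilde w_{\lambda'}\|_{L^2}\\
+\lambda^{d/2}\sum_{\mu\simeq\mu'\gtrsim\lambda}\|\tilde w_\mu\|_{L^2}\|f_{\mu'}\|_{L^2}.
\end{multline*}
We multiply by $\lambda^{d/2-1}$ and sum. Gronwall's lemma then yields
\begin{equation}\label{diff}
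\|f(t)\|_{\dot B^{d/2-1}_{2,1}}\le\|f(0)\|_{\dot B^{d/2-1}_{2,1}}\exp\Big(C\int_0^t\|\tilde w\|_{\dot B^{d/2}_{2,1}}\Big).
\end{equation}
This implies uniqueness.

\subsection{Global existence}

Assume $\eps>0$. Truncate $n_0$ and $u_0$ smoothly to larger and larger dyadic annuli in frequency. We obtain data for which $(n,u,E)$ belongs to every $H^k$. After passing to a subsequence, the corresponding $w^{(j)}_0$ satisfy $\sum_j\|w_0^{(j)}-w(0)\|_{\cH^{s-1}}\le\eps$. Hence
\begin{equation*}
m_\lambda a_\lambda=\sum_\mu\min\Big(\frac\lambda\mu,\frac\mu\lambda\Big)^{1/4}m_\mu\sup_j\|P_\mu w_0^{(j)}\|_{L^2}
\end{equation*}
defines an envelope which dominates all these data.

The system for $(c,u)$ is symmetric hyperbolic, and it is coupled through terms of order zero to $\partial_tE=-\nabla\Delta^{-1}\dv(\rho u)$. By the classical local theory \cite{Kato}, each truncated datum generates a smooth solution. This solution continues as long as $\rho\ge1/2$ and $\|(n,u)\|_{W^{1,\infty}}$ stays bounded.

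For such a solution, on compact time intervals, $\|w_\lambda\|_{L^2}=O(\min(\lambda,\lambda^{-k}))$ for every $k$. So $\|w_\lambda\|_{L^2}/a_\lambda\to0$ uniformly as $\lambda\to0$ or $\lambda\to\infty$. By Bernstein's inequality and \eqref{Dtriv}, the space-time terms in $a_\lambda^{-1}\|w_\lambda\|_{Y_\lambda}$ are small on short intervals, uniformly in $\lambda$. Therefore $\sup_\lambda a_\lambda^{-1}\|w_\lambda\|_{Y_\lambda}$ is a continuous function of $T$, and it is at most $1$ when $T=0$. Proposition \ref{MainProp} with $M=2C_0$ now shows that the approximate solutions are global, and that
\begin{equation}\label{final}
\|w_\lambda\|_{L^\infty L^2}+\jb{\lambda}^{-3}\|w_\lambda\|_{L^qL^p}\le C_0a_\lambda\qquad\text{on }[0,\infty).
\end{equation}
By \eqref{diff} and \eqref{final}, they converge in $C([0,T];\cH^{s-1})$ for every $T$. The limit solves \eqref{EP} and satisfies \eqref{final}.

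\subsection{Decay and scattering}

For each $\nu$, the function $t\mapsto\|w_\nu(t)\|_{L^\infty}$ belongs to $L^q(0,\infty)$, and it is Lipschitz by the equation. So it tends to $0$. By \eqref{final} and dominated convergence, $c$, $u$ and $\nabla\Delta^{-1}c$ tend to $0$ in $L^\infty$. As $c$ is bounded in $L^d$, also $\|c\|_{L^{d+1}}\to0$. It follows that
\begin{equation}\label{c2}
\|c^2\|_{\cH^s}\lesssim\|c\|_{L^{d+1}}^2+\|c\|_{L^\infty}\|c\|_{\dot H^s}\to0.
\end{equation}
Thus $(n,u,E)\to0$ in $L^\infty$.

By \eqref{final} and \eqref{c2}, scattering follows if $e^{it\Lambda}w_\lambda(t)$ converges in $L^2$ for each $\lambda$. With $Z$, $B$ and $\kappa$ as in Section \ref{SecStr}, define $U(t)\in L^2$ by
\begin{equation*}
\jb{U(t),\psi}=\jb{Z(t),(e^{-it\Lambda}\tilde P_\lambda\psi)\circ\kappa(t)}.
\end{equation*}
Given $t_0<\dots<t_k$ and $\psi_j$ with $\sum\|\psi_j\|_{L^2}^2\le1$, let $\zeta=e^{-it\Lambda}\tilde P_\lambda\psi_j$ on $(t_{j-1},t_j)$. By \eqref{zeta} and (Y3), $\|\zeta\|_{Y_\lambda}\lesssim1$. The identity \eqref{dual} holds on each of these intervals with $H=0$. So the proof of \eqref{key} gives, by duality,
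\begin{equation*}
\sum_j\|U(t_j)-U(t_{j-1})\|_{L^2}^2\le C_\lambda,
\end{equation*}
uniformly in the choice of the $t_j$. This holds for the approximate solutions, hence for their limit. Consequently $U(t)$ converges in $L^2$ as $t\to\infty$. Finally,
\begin{equation*}
\|U(t)-e^{it\Lambda}w_\lambda(t)\|_{L^2}\lesssim\lambda\|X(t)\|_{L^\infty}\|Z(t)\|_{L^2}+\|B(t)\|_{L^2}.
\end{equation*}
The first term tends to $0$ because $E$ does. So does the second: each dyadic term of $B$ is $O(\|w_{\mu_1}(t)\|_{L^\infty})$ in $L^2$, and \eqref{Bsup} allows dominated convergence. This completes the proof of Theorem \ref{Main}.\qed

\section{Appendix: analytical tools}

\subsection{Linear decay and products}

The Klein-Gordon group satisfies (see \cite{NS})
\begin{equation*}
\|e^{-it\Lambda}\tilde P_\lambda\|_{L^1\to L^\infty}\lesssim\jb{\lambda}^{d/2+1}|t|^{-d/2}.
\end{equation*}
The pair $(q,p)$ is Schr\"odinger admissible, and $(\frac d2+1)(\frac12-\frac1p)\le1$. So the theorem of Keel and Tao \cite{KT} gives, for $\zeta$ localized at $\lambda$ with $(\partial_t+i\Lambda)\zeta=H$,
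\begin{equation}\label{Str}
\|\zeta\|_{L^\infty L^2}+\jb{\lambda}^{-1}\|\zeta\|_{L^qL^p}\lesssim\|\zeta(t_0)\|_{L^2}+\jb{\lambda}\|H\|_{L^{q'}L^{p'}}.
\end{equation}
We also use the following standard product rules \cite[Chapter 2]{BCD}, valid for $d\ge2$ and $\tau\in\{\frac d2-1,\frac d2\}$:
\begin{equation}\label{product}
\begin{split}
\|fg\|_{\dot B^\tau_{2,1}}&\lesssim\|f\|_{\dot B^{d/2}_{2,1}}\|g\|_{\dot B^\tau_{2,1}},\\
\|fg\|_{\dot H^s}&\lesssim\|f\|_{L^\infty}\|g\|_{\dot H^s}+\|f\|_{\dot H^s}\|g\|_{L^\infty}.
\end{split}
\end{equation}

\subsection{Boundedness of pseudo-products}

Let $m$ be a symbol of size $1$ for $(\lambda_1,\lambda_2,\lambda_3)$, and let $\Phi$ be as in \eqref{phase}, now with arbitrary signs. The trilinear form $\Omega$ with symbol $m/\Phi$ treats the three frequencies alike. We may thus relabel them so that $\lambda_1=\nu$ is the smallest and $\lambda_2\simeq\lambda_3\simeq L$. Then
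\begin{equation*}
\Omega(f_1,f_2,f_3)=\iiint K(h,k)f_1(x-h)f_2(x-k)f_3(x)\,dh\,dk\,dx,
\end{equation*}
where $K$ is the inverse Fourier transform of $m/\Phi$ in $(\eta,\xi)=(\xi_1,\xi_2)$.

\begin{lem}\label{kernel}
We have
\begin{equation*}
\|K\|_{L^1}\lesssim\jb{\nu}^3,\qquad\big\|(\nu|h|+L|k|)K\big\|_{L^1}\lesssim\jb{\nu}^4.
\end{equation*}
If $\iota_2=\iota_3$, then $\|K\|_{L^1}\lesssim\jb{\nu}^4\jb{L}^{-1}$. If $\nu\le1$, then $m/\Phi$ is a symbol of size $1$.
\end{lem}

\begin{proof}
If all signs agree, or if $\iota_2=\iota_3$ and $\nu\ll L$, then $|\Phi|\simeq\jb{L}$. In this case $m/\Phi$ is a symbol of size $\jb{L}^{-1}$, and all the claims follow.

In the other cases, the bound for $\iota_2=\iota_3$ follows from the first one. There are two of the frequencies, $a$ and $b$, with $|a|\simeq\nu$, $|b|\simeq L$ and
\begin{equation*}
|\Phi|=\Lambda(a)+\Lambda(b)-\Lambda(a+b)=\frac{1+2(\Lambda(a)\Lambda(b)-a\cdot b)}{\Lambda(a)+\Lambda(b)+\Lambda(a+b)}.
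\end{equation*}
Note that $\Lambda(a)\Lambda(b)-|a||b|\ge\Lambda(b)/(2\Lambda(a))$, and that $|a\wedge b|=|\eta\wedge\xi|$. Hence $|\Phi|\gtrsim\jb{\nu}^{-1}$. For $\nu\ge1$, if $\vartheta$ is the angle between $\eta$ and $\xi$, we get more precisely
\begin{equation}\label{angle}
|\Phi|\gtrsim\nu^{-1}+\nu\sin^2\vartheta.
\end{equation}

We now work in the variables $(\eta/\nu,\xi/L)$. The function $\Psi=|\Phi|/\jb{\nu}$ has bounded derivatives of every order on a fixed neighborhood of the support of $m$. This is clear if $\nu\simeq L$. Otherwise it follows from $\Lambda(a+b)-\Lambda(b)=a\cdot\int_0^1\nabla\Lambda(b+\tau a)\,d\tau$. Since $\Psi$ is nonnegative, Taylor's formula gives $|\nabla\Psi|\lesssim\Psi^{1/2}$. As $\Psi\gtrsim\jb{\nu}^{-2}$, we deduce that $|\partial^\alpha\Psi|\lesssim\jb{\nu}^{|\alpha|}\Psi$ for every $\alpha$. Therefore
\begin{equation*}
|\partial^\alpha(m/\Phi)|\lesssim\jb{\nu}^{|\alpha|}|\Phi|^{-1},\qquad|\alpha|\le10.
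\end{equation*}
This proves the last claim.

By \eqref{angle}, the $L^2$ norm of $1/\Phi$ on the support of $m$ is $\lesssim\jb{\nu}^{(3-d)/2}$. Let $\tilde K(z)$, $z\in\R^{2d}$, be the rescaled kernel. By Cauchy-Schwarz and Plancherel,
\begin{equation*}
\int\Big(1+\frac{|z|}{\jb{\nu}}\Big)|\tilde K|\,dz\lesssim\jb{\nu}^d\Big\|\Big(1+\frac{|z|}{\jb{\nu}}\Big)^{d+2}\tilde K\Big\|_{L^2}\lesssim\jb{\nu}^{\frac{d+3}2}\le\jb{\nu}^3.
\end{equation*}
This gives the first two bounds.
\end{proof}

The last lemma says that $\cT$ acts on $\Omega$ almost as a derivation. It is the reason why the normal form loses no derivative on the high frequency, and no negative power of the low one.

\begin{lem}\label{leib}
Let $f_j$ be localized at $\lambda_j$, and let $\Omega_j^\sigma$ be the value of $\Omega$ when $f_j$ is replaced by $\cT^{\iota_j}[w_\sigma]f_j$. Then, for every $\sigma$,
\begin{align*}
\Omega_j^\sigma&\prec\jb{\nu}^3\Big(1+\frac{\lambda_j}\sigma\Big)\int w_\sigma f_1f_2f_3,\\
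\Omega_1^\sigma+\Omega_2^\sigma+\Omega_3^\sigma&\prec\jb{\nu}^4\int w_\sigma f_1f_2f_3.
\end{align*}
\end{lem}

\begin{proof}
We drop the index $\sigma$ from $u$, $c$ and $\theta$, so that
\begin{equation*}
\cT^{\iota}[w_\sigma]=u\cdot\nabla+\tfrac12\theta+\iota\tfrac i4(c\Lambda+\Lambda c).
\end{equation*}
Because of the supports of $m$ and $\widehat{f_j}$, we may replace $\Lambda$ by $\Lambda_{\lambda_j}$ in $\Omega_j^\sigma$. The first bound then follows from \eqref{uc} and Lemma \ref{kernel}.

In the second bound, the terms $\frac12\theta$ are acceptable. From the transport terms we subtract
\begin{equation*}
\iiint K\,u(x)\cdot\nabla_x\big[f_1(x-h)f_2(x-k)f_3(x)\big]\,dh\,dk\,dx=-\Omega(f_1,f_2,\theta f_3),
\end{equation*}
which is acceptable as well. What is left involves
\begin{equation*}
(u(x-h)-u(x))\cdot\nabla f_1(x-h)\qquad\text{and}\qquad(u(x-k)-u(x))\cdot\nabla f_2(x-k).
\end{equation*}
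It is controlled by $\nabla u\prec w_\sigma$ and the bound on $(\nu|h|+L|k|)K$.

The term $c\Lambda+\Lambda c$ in $\Omega_j^\sigma$ costs a factor $\jb{\lambda_j}\|K\|_{L^1}$. This is acceptable for $j=1$. It is also acceptable for $j=2,3$ if $L\le1$ or $\iota_2=\iota_3$.

Assume finally that $L>1$ and $\iota_2=-\iota_3$. We use the same truncation $\Lambda_L$ for $j=2$ and $j=3$, and note that $[\Lambda_L,\beta]f\prec\nabla\beta\,f$ for any function $\beta$. Up to acceptable commutators, we must bound
\begin{equation*}
\iiint Kf_1(x-h)\big[c(x-k)(\Lambda_Lf_2)(x-k)f_3(x)-f_2(x-k)c(x)(\Lambda_Lf_3)(x)\big]\,dh\,dk\,dx.
\end{equation*}
Replacing $c(x-k)$ by $c(x)$ creates an error which is controlled by $\nabla c\prec w_\sigma$ and the bound on $L|k|K$. With $\beta=c\,f_1(\cdot-h)$, the integral in $x$ then equals $\int f_2(x-k)[\Lambda_L,\beta]f_3\,dx$. Since $\nabla\beta\prec\jb{\nu}w_\sigma f_1$, the proof is complete.
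\end{proof}

\end{document}
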